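\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\title{\textbf{Cremona transformations and diffeomorphisms\\ of the four-sphere}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Cr}{Cr}

\begin{document}

\maketitle

\paragraph{Abstract.} We prove that, for every positive integer $k$, each diffeomorphism of the four-sphere is a $\C^k$ limit of real Cremona transformations that are diffeomorphisms of class $\C^k$. This includes the exotic diffeomorphisms, which lie outside the reach of the approximation theorems of Lukacki\u{\i} and of Koll\'ar and Mangolte. Moreover, the group of these Cremona transformations is weakly homotopy equivalent to the full diffeomorphism group. Both results also hold for the complex projective plane, regarded as a real fourfold.

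\section{Introduction}

Real algebraic varieties and regular maps are understood as in \cite{BCR}. We regard $\CC^n$ and $\CP^n$ as real algebraic varieties of dimension $2n$. Topological terms refer to the Euclidean topology unless the Zariski topology is named, and \emph{smooth} means of class $\C^\infty$. A continuous function on a nonsingular variety is \emph{rational} if it is regular on a Zariski open dense subset. Rational functions of class $\C^k$ are also known as $k$-regulous functions \cite{FHMM}.

For a compact nonsingular variety $X$, let $\Aut(X)$ be the group of its biregular automorphisms. Let $\Diff^k(X)$ be the group of its $\C^k$ diffeomorphisms, with the $\C^k$ topology.

Koll\'ar and Mangolte \cite{KM} proved that $\Aut(X)$ is dense in $\Diff^\infty(X)$ for every rational surface $X$. The basic problem in higher dimensions is whether every diffeomorphism of the unit sphere $\Sp^n$ can be approximated by Cremona transformations. In the introduction of \cite{KM}, density of $\Aut(\Sp^n)$ is stated as a consequence of a theorem of Lukacki\u{\i} \cite{L}. That theorem, however, concerns the identity component of $\Diff^\infty(\Sp^n)$, so it accounts only for diffeomorphisms isotopic to isometries. By the theorems of Smale and Cerf, this covers everything for $n=2,3$. It does not for $n=4$: Kang, Park and Taniguchi \cite[Theorem 1.1]{KPT} have recently proved that $\Sp^4$ has an orientation preserving diffeomorphism that is not smoothly isotopic to the identity, a fact announced earlier by Gabai, Gay and Hartman.

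We solve the approximation problem for $\Sp^4$ in every finite class of differentiability.

\begin{definition}\label{1.1}
Let $X$ be a compact nonsingular rational variety and let $k$ be a positive integer. A \emph{Cremona transformation of class $\C^k$} of $X$ is a $\C^k$ diffeomorphism of $X$ that restricts to a biregular isomorphism between two Zariski open dense subsets. These transformations form a subgroup $\Cr^k(X)$ of $\Diff^k(X)$, which is given the induced topology.
\end{definition}

\begin{theorem}\label{1.2}
Let $X$ be $\Sp^4$ or $\CP^2$, and let $k$ be a positive integer. Then $\Cr^k(X)$ is dense in $\Diff^k(X)$, and the inclusion map
$$\Cr^k(X)\hookrightarrow\Diff^k(X)$$
is a weak homotopy equivalence.
\end{theorem}

A diagonal choice gives the following consequence.

\begin{corollary}\label{1.3}
For every smooth diffeomorphism $f$ of $\Sp^4$ there are transformations $f_\nu\in\Cr^\nu(\Sp^4)$, $\nu\geq1$, which converge to $f$ in the $\C^k$ topology for every $k$.
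\end{corollary}

\begin{example}\label{1.4}
The path components of $\Diff^k(\Sp^4)$ are open, and they correspond bijectively to the smooth isotopy classes. Hence every isotopy class is represented by a Cremona transformation of class $\C^k$. In view of \cite{KPT}, some orientation preserving element of $\Cr^k(\Sp^4)$ is not isotopic to the identity through diffeomorphisms.
\end{example}

Our transformations are in general not biregular: their rational expressions may have real base points, across which they extend as $\C^k$ diffeomorphisms. We do not settle whether $\Aut(\Sp^4)$ itself is dense. Since smooth rational functions are regular \cite{FHMM}, that would be the case $k=\infty$. Nor do we treat spheres of higher dimension.

The proof needs no generators of the mapping class group. By Quinn's stable isotopy theorem, a given orientation preserving diffeomorphism of $\Sp^4$ becomes isotopic to the identity on a suitable complex blow-up $N$ of $\Sp^4$. (For a related description of such diffeomorphisms by loops of $2$-spheres, see Gay \cite{Gay}.) On $N$ we approximate it by biregular automorphisms, using twisting maps of the kind found in \cite{HM,KM}. These automorphisms displace the exceptional spheres, so they do not descend to $\Sp^4$. The main work, done in Section \ref{s3}, is to move the spheres back exactly, and to high order, by a small Cremona transformation. For this we change one coordinate at a time, as Jelonek \cite{J} and Mella and Polastri \cite{MP} do for birational embeddings, while controlling differentiability and size at all real points. Jets are adjusted by the shears and overshears of Anders\'en and Lempert \cite{AL}.

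\section{Complex blow-ups of the four-sphere}\label{s2}

The topological input combines a theorem of Kreck \cite{Kr} with one of Quinn \cite[Theorem 1.4]{Q}. The proof of the latter was completed in \cite{GGHKP}; see also \cite[Theorem 2.5]{Gab}.

\begin{theorem}[see \cite{Kr,Q,GGHKP}]\label{2.1}
Let $X$ be a closed simply connected smooth $4$-manifold. Every orientation preserving diffeomorphism of $X$ that acts trivially on $H_2(X;\mathbb Z)$ is isotopic to a diffeomorphism $f$ with the following properties: $f$ is the identity on a ball $\Delta$, and for some $m$ the diffeomorphism $f\#\id$ of $X\#m(\Sp^2\times\Sp^2)$, the sum being formed inside $\Delta$, is smoothly isotopic to the identity.
\end{theorem}

Identify $\Sp^4$ with $\CC^2\cup\{\infty\}$ by stereographic projection, and let $(x,y)$ be the coordinates on $\CC^2$. Choose distinct points $p_j=(c_j,0)$, $1\leq j\leq r$. For each $j$, let $x_j$ be either $x-c_j$ or its complex conjugate. The formula
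$$(x_j,y)=\bar t\,v/|v|^2,\qquad v=(v_1,v_2),$$
defines a regular map $\beta_j$ from $\CP^2$, with coordinates $[t:v_1:v_2]$, to $\Sp^4$. It contracts the line $t=0$ to $p_j$ and is biregular over $\Sp^4\setminus\{p_j\}$.

\begin{definition}\label{2.2}
The fiber product $N$ of $\beta_1,\ldots,\beta_r$ over $\Sp^4$ is called a \emph{complex blow-up} of $\Sp^4$. We write $Z_j$ for the preimage of $p_j$ in $N$.
\end{definition}

Near $Z_j$, the variety $N$ is
$$\{(x_j,y,\ell)\in\CC^2\times\CP^1:\ (x_j,y)\in\ell\}.$$
Thus $N$ is a connected sum of $r$ copies of $\CP^2$, whose orientations can be prescribed by the choice of the $x_j$. For $r=0$ it is $\Sp^4$, and for $r=1$ it is $\CP^2$. Let $q_j=[0:1]$ and $q_j'=[1:0]$ in $Z_j=\CP^1$, and let $F$ be the set of these $2r$ points. For a positive integer $K$, let $\mathcal A_K\subset\Aut(N)$ be the group of automorphisms having the same $K$-jet as the identity at every $q_j$.

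Given a subgroup $\mathcal A$ of $\Aut(N)$, consider the smooth one-parameter families $g_t\in\mathcal A$ with $g_0=\id$. Let $\g(\mathcal A)$ be the $\C^\infty$ closure of the set of their initial velocity fields.

\begin{lemma}\label{2.3}
The set $\g(\mathcal A)$ is a Lie algebra, invariant under $\mathcal A$. Let $B$ be a compact ball and let $H:B\times[0,1]\to\Diff^\infty(N)$ be a smooth family of isotopies, starting at the identity and generated by time-dependent fields in $\g(\mathcal A)$. Then $H$ is a uniform limit of continuous maps $B\times[0,1]\to\mathcal A$ that send $B\times\{0\}$ to the identity.
\end{lemma}

\begin{proof}
Composition, reparametrization and conjugation of families show that $\g(\mathcal A)$ is an $\mathcal A$-invariant vector space. Differentiating $(g_t)_*V$ shows that it is closed under brackets. Using a partition of unity on $B\times[0,1]$, approximate the field generating $H$ by a finite sum $\sum a_i(b,t)V_i$, where $V_i$ is the initial velocity of a family $g^i$ in $\mathcal A$. This sum is the initial velocity of
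$$s\mapsto g^1_{a_1(b,t)s}\circ\cdots\circ g^l_{a_l(b,t)s}.$$
Euler's method, with these maps as steps, gives the required approximations. They converge with all derivatives, as one sees by applying the usual error estimate on jet bundles.
\end{proof}

\begin{lemma}\label{2.4}
The Lie algebra $\g=\g(\mathcal A_K)$ contains every smooth vector field whose support is disjoint from $F$. If $X$ is $\Sp^4$ or $\CP^2$, then $\g(\Aut(X))$ contains all smooth vector fields.
\end{lemma}

\begin{proof}
The second assertion follows from the first, since $\Aut(X)$ is transitive. For the first, it suffices to treat fields supported in a small neighborhood of a point $m\in N\setminus F$.

We use the following lifting criterion. Let $\lambda$ be a complex valued regular germ at $p_j$ in the ideal $(x_j,y)$. Let $T$ be a biregular germ at $p_j$ such that $T-\id$ is divisible by $|\lambda|^{2K+2}$. Then $(x_j,y)\circ T=A\cdot(x_j,y)$ for a regular complex matrix $A$ such that $A-I$ vanishes to order at least $2K+1$ at $p_j$. Letting $A$ act on $\ell$, we obtain a regular lift of $T$ near $Z_j$, with the same $K$-jet as the identity along $Z_j$.

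Suppose first that $m$ lies on no $Z_j$, and regard it as a point of $\Sp^4\subset\R^5$. After multiplication by the denominator of the stereographic projection, the functions $x_j$, $y$, $|x_j|^2+|y|^2$ become restrictions of complex valued affine functions on $\R^5$. They span a three-dimensional space $\Lambda_j$, whose only common zero on $\Sp^4$ is $p_j$. The elements of $\Lambda_j$ vanishing at $m$ form a plane, and their linear parts restrict isomorphically to a general $2$-plane $E\subset\R^5$. For such an $E$ there is therefore $\lambda_j\in\Lambda_j$, constant along $E$, with $\lambda_j(m)\neq0$.

For a real polynomial $a$ on $E^\perp$, put $\alpha=a\prod_j|\lambda_j|^{2K+2}$. Identify $E$ with $\CC$ and multiply the $E$-component of each point by
$$(1+it\alpha)/(1-it\alpha).$$
This is an automorphism of $\Sp^4$, with inverse obtained by changing the sign of $t$. It lifts to an element of $\mathcal A_K$. The initial velocity is $2\alpha\,\partial_\theta$, where $\theta$ is the polar angle in $E$. By the Weierstrass theorem, $\g$ contains $a\,\partial_\theta$ for every smooth rotation invariant function $a$ supported near the circle through $m$.

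Take two general mutually orthogonal planes $E,E'$. Near $m$ use coordinates $(\theta,\theta',\xi)$, where $\xi$ consists of two invariants of both rotations. For $a=a(\theta',\xi)$, $b=b(\theta,\xi)$ and $H=ab$, we have
$$[a\,\partial_\theta,\,b\,\partial_{\theta'}]=H_\theta\,\partial_{\theta'}-H_{\theta'}\,\partial_\theta .$$
Sums of such products are dense, so the field on the right belongs to $\g$ for every $H$ supported near $m$. The round volume form is $\Omega=d\theta\wedge d\theta'\wedge\omega$, with $\omega$ a $2$-form in $\xi$. The contraction of $\Omega$ with our field is $-d(H\omega)$. As $(E,E')$ varies, the values $\omega(m)$ span $\Lambda^2T^*_m\Sp^4$, because this space is irreducible under $O(4)$. Identifying fields with $3$-forms by means of $\Omega$, we conclude that $\g$ contains $d\eta$ for every $2$-form $\eta$ supported near $m$.

A M\"obius change of coordinates multiplies the space of affine functions by a positive regular function. The argument therefore applies equally to the transformed round metric, with volume form $\Omega/\sigma$, and shows that $\g$ contains $\sigma\,d\eta$. Hence $\g$ contains
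$$d(\sigma\eta)-\sigma\,d\eta=d\sigma\wedge\eta .$$
Two M\"obius transformations for which the covectors $d\sigma(m)$ are independent now yield all fields supported near $m$.

Suppose next that $m\in Z_j\setminus F$. On the source of $\beta_j$ consider the automorphism
$$[t:v]\mapsto\Big[v_1+\frac{1+i\alpha}{1-i\alpha}(t-v_1):v\Big],\qquad
\alpha=\Big(\frac{|v_1v_2|}{|t-v_1|^2+|v|^2}\Big)^{2K+2}.$$
Near the points $p_i$, $i\ne j$, the function $\alpha$ is divisible by $|y|^{2K+2}$. It also vanishes to order $2K+2$ at $q_j$. Thus the automorphism lifts to an element of $\mathcal A_K$. It sends $m$ to a point with $t\ne0$ and $v_2\neq0$, which lies on no $Z_i$. The invariance of $\g$ under $\mathcal A_K$ reduces this case to the previous one.
\end{proof}

The substitution $y=z\,x_1\cdots x_r$ identifies $\R^4=\CC^2$, with coordinates $(x,z)$, with a Zariski open subset $U$ of $N$. Its complement consists of $\infty$ and the strict transforms of the planes $x=c_j$. In this chart the exceptional spheres become parallel planes:
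$$P_j:=Z_j\cap U=Z_j\setminus\{q_j\}=\{x=c_j\}.$$
Let $P$ be the union of some of these planes. Let $\Sigma$ be the disjoint union of their real projective closures $\Sigma_j\cong\PP^2(\R)$, and let $L\subset\Sigma$ be the union of the lines at infinity. The function $\rho=(1+|z|^2)^{-1}$ is regular on $\Sigma$ and vanishes to second order along $L$.

In all statements about sequences we allow finitely many terms to be discarded.

\begin{definition}\label{2.5}
A sequence of functions $\theta_\nu$ on $P$ is \emph{$K$-small} if the functions $\rho^{-K}\theta_\nu$ extend to regular functions on $\Sigma$ that tend to $0$ in $\C^\infty(\Sigma)$. A sequence of functions $\varphi_\nu$ on a Euclidean space is \emph{$s$-null} if the $\varphi_\nu$ are rational, of class $\C^s$, and
$$\max_{|\alpha|\leq s}\ \sup_p\,(1+|p|)^s\,|\partial^\alpha\varphi_\nu(p)|\longrightarrow0.$$
Both terms are applied to maps componentwise.
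\end{definition}

The next result is proved in Section \ref{s3}.

\begin{theorem}\label{2.6}
For all integers $s\geq k\geq1$ there is an integer $K$ with the following property. Let $g_\nu$ be regular maps from Zariski open neighborhoods of $P$ in $\R^4$ to $\R^4$. Assume that:
\begin{enumerate}
\item[(i)] $g_\nu$ maps $P$ biregularly onto a Zariski closed subvariety of $\R^4$,
\item[(ii)] the sequence $\partial^\alpha(g_\nu-\id)|_P$ is $K$-small for every $\alpha$ with $|\alpha|\leq k$.
\end{enumerate}
Then there are birational $\C^s$ diffeomorphisms $h_\nu$ of $\R^4$ such that $h_\nu-\id$ is $s$-null, and $h_\nu$ has the same $k$-jet as $g_\nu$ at every point of $P$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{1.2}]
Write $X$ as the complex blow-up of $\Sp^4$ at no point or at $p_1$. Any complex blow-up $N$ at additional points $p_j$, $j\in J$, then maps to $X$. We take $P=\bigcup_{j\in J}P_j$.

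\medskip\noindent
\emph{Step 1. Reduction to an isotopy of $N$.}
For density it is enough to approximate a smooth diffeomorphism $f$ of $X$. After composing with a reflection of $\Sp^4$ or with complex conjugation on $\CP^2$, we may assume that $f$ preserves the orientation and acts trivially on $H_2$. By Lemmas \ref{2.3} and \ref{2.4}, diffeomorphisms isotopic to the identity are limits of elements of $\Aut(X)$. We are thus free to change $f$ by an isotopy, and we take $f$, $\Delta$ and $m$ as in Theorem \ref{2.1}.

The extension of $f$ remains isotopic to the identity after a further summand $\CP^2$ is added inside $\Delta$. Indeed, the isotopy can be made stationary on a small ball at the cost of a Dehn twist along the boundary of that ball. This twist is undone on the punctured $\CP^2$ by the circle action $[t:v_1:v_2]\mapsto[t:e^{i\theta}v_1:v_2]$. Now recall \cite{W} that
$$m(\Sp^2\times\Sp^2)\,\#\,\CP^2\cong(m+1)\CP^2\,\#\,m\overline{\CP^2}.$$
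Choose $N$ with these $2m+1$ additional summands. After conjugating $f$ by a diffeomorphism isotopic to the identity, we may assume that the interior of $\Delta$ contains the image of $F$, and in particular all the points being blown up. Then $f$ lifts to a diffeomorphism $f_N$ of $N$ that is isotopic to the identity. Moreover, $f_N$ is the identity near $F$ and near the $Z_j$, $j\in J$.

Since $N$ is simply connected and not spin, its oriented frame bundle is simply connected. So is the space of ordered configurations of $|F|$ positively framed points of $N$. By isotopy extension, $f_N$ is therefore isotopic to the identity relative to a neighborhood of $F$. Lemmas \ref{2.3} and \ref{2.4} now give, for any $K'$, a sequence $g_\nu\in\mathcal A_{K'}$ converging to $f_N$ in the $\C^\infty$ topology.

\medskip\noindent
\emph{Step 2. Moving the exceptional spheres back.}
We apply Theorem \ref{2.6} with $2k$ in place of $k$, and first choose $s$. On $U=\R^4$, the regular functions on $N$ and the coefficients of regular vector fields on $N$ have polynomial growth, as do their derivatives. Suppose that $h_\nu-\id$ is $s$-null and that $\varphi$ is a coordinate of a fixed algebraic embedding of $N$. For large $s$, the derivatives of $\varphi\circ h_\nu-\varphi$ of order at most $2k+1$, taken along a fixed finite spanning set of regular vector fields, tend to zero at $N\setminus U$. They also tend to zero uniformly as $\nu\to\infty$. By Hestenes' lemma, extending $h_\nu$ by the identity gives $\C^{2k+1}$ maps of $N$ that converge to the identity. In particular, they are diffeomorphisms. Fix such an $s\geq2k+1$ and the corresponding $K$.

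We check that (i) and (ii) hold if $K'$ is large. Near $q_j$, use the coordinates $(\zeta,y)$, where $\zeta=x_j/y$. Here $U$ is the set $\zeta\neq0$, and
$$x_j=\zeta y,\qquad z=\Big(\zeta\prod_{i\neq j}x_i\Big)^{-1}.$$
The inclusion $P_j\subset Z_j$ extends to a regular map $\Sigma_j\to Z_j$, the real blow-up of $q_j$. Near $L$, the quotient $|\zeta|^2/\rho$ is regular and nowhere zero, and $|\zeta\circ g_\nu|^2/|\zeta|^2$ tends to $1$ in $\C^\infty$. Together with compactness away from $q_j$, this shows that $g_\nu(P_j)=g_\nu(Z_j)\cap U$. Thus (i) holds.

The function $z$ and the coordinate vector fields of $U$ become regular at $q_j$ after multiplication by $|\zeta|^2$. Hence, for $|\alpha|\le2k$, each component of $\partial^\alpha(g_\nu-\id)$ has the form
$$R_\nu\big/\big(|\zeta|^2\,|\zeta\circ g_\nu|^2\big)^c$$
near $q_j$, where $c$ depends only on $k$. The numerators $R_\nu$ are regular, tend to $0$ in $\C^\infty$, and vanish at $q_j$ to order at least $K'-2k$. On $\Sigma_j$ they are divisible by $\rho^{K+2c}$ once $K'\geq2(k+K+2c)$. This proves (ii).

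Let $h_\nu$ be given by Theorem \ref{2.6}, and put $G_\nu=h_\nu^{-1}\circ g_\nu$. These birational diffeomorphisms of $N$ converge to $f_N$ in $\C^{2k+1}$. They have the same $2k$-jet as the identity along $P$, hence along every $Z_j$ with $j\in J$.

\medskip\noindent
\emph{Step 3. Descent to $X$.}
The map $G_\nu$ induces a birational homeomorphism $f_\nu$ of $X$. Away from the points $p_j$, $j\in J$, the $f_\nu$ converge to $f$ in $\C^k$. Near such a point, let $v=(x_j,y)$. By Taylor's formula on $N$, the derivatives of $v\circ G_\nu-v$ of order at most $k$ are bounded by $\varepsilon_\nu|v|^{k+1}$, with $\varepsilon_\nu\to0$. The derivatives of order $i$ of the map $v\mapsto(v,[v])$ are $O(|v|^{-i})$. By the chain rule, the derivatives of $f_\nu-\id$ of order at most $k$ are $O(\varepsilon_\nu|v|)$. Therefore $f_\nu$ is of class $\C^k$ on all of $X$ and converges to $f$ in $\C^k$. It is then a diffeomorphism, so $f_\nu\in\Cr^k(X)$. This proves density.

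\medskip\noindent
\emph{Step 4. Homotopy groups.}
Let $B$ be a compact ball and let $\varphi:B\to\Diff^k(X)$ be continuous. We construct a homotopy $\Phi_t$, $0\le t\leq1$, with $\Phi_1=\varphi$ and $\Phi_t(B)\subset\Cr^k(X)$ for $t<1$. If $\varphi(\partial B)\subset\Cr^k(X)$, this is a homotopy of pairs, so its existence proves the weak homotopy equivalence.

By smoothing and Lemmas \ref{2.3} and \ref{2.4}, every continuous family of paths in $\Diff^k(X)$, parametrized by $B$ and starting at the identity, is a uniform limit of such families in $\Aut(X)$. By density, $\varphi$ is homotopic to a constant map with value in $\Cr^k(X)$. Hence there is a map $\varphi_1:B\to\Cr^k(X)$ as close to $\varphi$ as we wish.

Suppose that $\varphi_\nu:B\to\Cr^k(X)$ is close to $\varphi$. Join the identity to $\varphi(b)\circ\varphi_\nu(b)^{-1}$ along short geodesics of $X$, approximate this family of paths in $\Aut(X)$, and compose with $\varphi_\nu$. We obtain a homotopy in $\Cr^k(X)$ from $\varphi_\nu$ to a map $\varphi_{\nu+1}$ arbitrarily close to $\varphi$. These homotopies can be made to converge uniformly to $\varphi$, and their concatenation is $\Phi$.
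\end{proof}

\section{Extending maps from parallel planes}\label{s3}

It remains to prove Theorem \ref{2.6}. Renumber the planes so that $P=P_1\cup\cdots\cup P_r$. We often omit the index $\nu$. A \emph{unit} is a nowhere vanishing regular function. Two standard facts are used:
\begin{enumerate}
\item[(a)] A smooth function on a compact nonsingular variety, whose restriction to a nonsingular Zariski closed subvariety is regular, is a $\C^\infty$ limit of regular functions with the same restriction \cite[Lemma 12.5.5]{BCR}.
\item[(b)] The restriction of a continuous rational function on $\R^4$ to an affine plane is rational \cite{KN}.
\end{enumerate}

Call a vector $e\in\R^4$ \emph{transverse} if the sets $P_j+\R e$ are distinct hyperplanes. Let $w_e$ be a nonzero linear form vanishing on $e$ and on the plane $x=0$. Let $u:\R^4\to\R^2$ be a linear map that vanishes on $e$ and equals $z$ on that plane. We write
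$$\pi_e=(u,w_e):\R^4\to\R^2\times\R\subset W:=\PP^2(\R)\times\PP^1(\R).$$

A \emph{$K$-small perturbation}, with $K\geq1$, is a sequence of maps $\iota_\nu:P\to\R^4$ whose difference from the inclusion is $K$-small. The maps $\pi=\pi_e\circ\iota_\nu$ extend to regular maps $\Sigma\to W$. These converge in $\C^\infty$ to the biregular embedding defined by $\pi_e|_P$, and they agree with it on $L$. In particular, they are smooth embeddings.

Their complexifications need not be injective. Call $p\in P$ \emph{simple} for $\pi$ if it is the only complex point of the union of projective planes $\Sigma$ that corresponds to $\pi(p)$ under the Zariski closure of the graph of $\pi$. Call $\pi$ \emph{good} if all but finitely many points of $P$ are simple. This does not depend on the choice of $u$.

\begin{lemma}\label{3.1}
Let $\pi:\Sigma\to W$ be good, and let $\varphi_0$ be a smooth function on $W$ such that $\theta=\varphi_0\circ\pi$ is regular. Then, for every $n$, the function $\varphi_0$ is a $\C^n$ limit of rational $\C^n$ functions $\varphi$ with $\varphi\circ\pi=\theta$.
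\end{lemma}

\begin{proof}
Let $B$ be the union of $L$ and the points that are not simple, and let $I$ be its ideal in the ring of regular functions on $\Sigma$. The map $\pi$ takes $B$ biregularly onto a disjoint union of lines and points, with ideal $I'$. Since $\pi$ is an injective immersion, the pullback of $I'$ generates $I$.

We claim that, for each $l$, the function $\varphi_0$ is a $\C^\infty$ limit of regular functions $\varphi$ with $\theta-\varphi\circ\pi\in I^l$. For $l=0$ this is the Weierstrass theorem. Given such a $\varphi$, the class of $\theta-\varphi\circ\pi$ is a small regular section of the vector bundle $I^l/I^{l+1}$ over $B$. Fix generators $f_i$ of $(I')^l$ and a regular right inverse of the surjection onto this bundle that they define. The section is then a combination of the $f_i\circ\pi$ with small regular coefficients on $B\cong\pi(B)$. By (a), the coefficients extend to small regular functions $\varphi_i$ on $W$. Replacing $\varphi$ with $\varphi+\sum f_i\varphi_i$ proves the claim for $l+1$.

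It now suffices to find $l$ such that every $\theta_1\in I^l$ has the form $\varphi_1\circ\pi$, where $\varphi_1$ is a rational $\C^n$ function that is small in $\C^n$ when $\theta_1$ is small in $\C^\infty$.

Let $Y\subset\PP^2\times\PP^1$ be the closure of the image of $\pi$, as a reduced scheme over $\R$. If $p$ is simple, then the projection of the closed graph onto $Y$ has a single point over $\pi(p)$ and is unramified there. Being proper, it is an isomorphism over a neighborhood of $\pi(p)$. Hence $\pi^{-1}$ is an open immersion outside a closed subset $Y_0\subset Y$ disjoint from $\pi(\Sigma\setminus B)$.

By resolution of singularities \cite{H}, there is a composite of blow-ups $\omega:W'\to W$, with nonsingular centers over $Y_0$, such that:
\begin{itemize}
\item the strict transform $\Sigma'$ of $Y$ is nonsingular and has simple normal crossings with the exceptional divisor,
\item $\kappa=\pi^{-1}\circ\omega:\Sigma'\to\Sigma$ is a morphism.
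\end{itemize}
Pass to real points. Let $\epsilon$ be the sum of the squares of generators of the ideal of the exceptional divisor. Locally, $\epsilon$ is a unit times the square of a product of coordinates. Its zeros on $\Sigma'$ lie in $\kappa^{-1}(B)$. Consequently, if $\theta_1\in I^{2a}$, then $(\theta_1\circ\kappa)/\epsilon^a$ is regular on $\Sigma'$, and it is small in $\C^\infty$ when $\theta_1$ is. By (a), it extends to a small regular function $\varphi'$ on $W'$.

Regular vector fields on $W$ lift to $W'$ after multiplication by a fixed power of $\epsilon$. Thus, for $a$ large enough, independently of $\theta_1$, the derivatives of $\varphi_1=(\epsilon^a\varphi')\circ\omega^{-1}$ of order at most $n$ tend to zero along the image of the exceptional divisor. They are also bounded by a constant times $\|\varphi'\|_{\C^n}$. Extended by zero, $\varphi_1$ has the required properties, with $l=2a$.
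\end{proof}

\begin{lemma}\label{3.2}
Let $\iota'$ be a $K$-small perturbation whose terms map $P$ biregularly onto Zariski closed subvarieties of $\R^4$. Then there are $K$-small perturbations $\iota^0,\ldots,\iota^5$, where $\iota^0$ is the inclusion and $\iota^5=\iota'$, with the following property. For $1\le i\le5$ there is a transverse vector $e$, independent of $\nu$, such that $\pi_e\circ\iota^{i-1}=\pi_e\circ\iota^i$ and this map is good.
\end{lemma}

\begin{proof}
We first show that $\pi_e\circ\iota'$ is good for general $e$. Let $V\subset\PP^4(\CC)$ be the Zariski closure of $\iota'(P)$, and assume that the point at infinity $[e]$ is not on $V$. If $p$ is not simple, the line $\iota'(p)+\CC e$ meets $V$ at another point. This point is not real, because $\pi_e\circ\iota'$ is injective. So the line meets $V$ in at least three distinct points.

Let $T$ be an irreducible component of the variety of triples $(a_1,a_2,a_3)$ of distinct affine points of $V$ lying on a line not contained in $V$. The three projections $T\to V\times V$ have finite fibers, so $\dim T\leq4$. If $\dim T\leq3$, the direction map $T\to\PP^3(\CC)$ has finite general fibers. If $\dim T=4$, then at a general triple the points $a_1,a_2$ move independently on $V$. Moving one at a time shows that $T_{a_1}V$ and $T_{a_2}V$ lie in $T_{a_3}V+\CC(a_2-a_1)$. The direction map then has rank at most $2$ and is not dominant. Thus a general direction occurs for only finitely many triples. As the sequence is countable, one real vector $e_1$ works for all of its terms.

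Complete $e_1$ to a general basis $e_1,\ldots,e_4$ of transverse vectors. We may assume that any two of the dual coordinates restrict to a coordinate system on the planes $P_j$. Denote the components of the inclusion by $\iota_i$ and those of $\iota'$ by $\iota_i'$. For a function $a=\iota_1+\delta$, put
$$\iota^1=(a,\iota_2,\iota_3,\iota_4),\quad
\iota^2=(a,\iota_2',\iota_3,\iota_4),\quad
\iota^3=(a,\iota_2',\iota_3',\iota_4),\quad
\iota^4=(a,\iota_2',\iota_3',\iota_4').$$
The first of the five projections is linear, hence good, and the last is $\pi_{e_1}\circ\iota'$. The other three have the form $(a,\psi)$, where $\psi$ is $(\iota_3,\iota_4)$, $(\iota_2',\iota_4)$ or $(\iota_2',\iota_3')$. Each $\psi$ extends to a regular diffeomorphism $\Sigma_j\to\PP^2(\R)$ for every $j$.

Choose a positive quadratic polynomial $D(z)$ whose projective conic has no real points and avoids the finitely many complex indeterminacy points of the maps $\psi$. On $P_j$ set
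$$\delta=Q_j/D^{K+1},$$
where $Q_j$ is a real polynomial of degree at most $2$. We claim that $(a,\psi)$ is good for general $Q=(Q_j)$. Taking $Q$ sufficiently small for each $\nu$ then completes the proof.

Discard the finitely many $p\in P$ for which infinitely many complex points correspond to $\psi(p)$. Let $p'\neq p$ correspond to $(a,\psi)(p)$. Then $p'$ is not real. If $p'$ lies on the conic or at infinity, it must be an indeterminacy point of $a$, since $a(p)$ is finite. There are finitely many nonreal such points. They all lie on the conic, where $\psi$ is defined, so they account for finitely many $p$.

The remaining pairs $(p,p')$ belong to a semialgebraic set of real dimension at most $2$ that does not depend on $Q$, and they satisfy $a(p')=a(p)$. Quadratic polynomials take independent values at $p$, $p'$ and $\overline{p'}$. Hence this equation imposes two independent real affine conditions on $Q$. Counting dimensions, we see that it has finitely many solutions $(p,p')$ for general $Q$.
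\end{proof}

Lemmas \ref{3.1} and \ref{3.2} will produce shears, which are not asymptotic to the identity at infinity. We shall correct this by taking a commutator with the following automorphism.

\begin{lemma}\label{3.3}
Let $k,M$ be positive integers and let $\mathcal E$ be a finite set of transverse vectors. There is a biregular automorphism $b$ of $\R^4$ such that $b^{\pm1}-\id$ and all their derivatives are $O(|p|^{1-2M})$ at infinity, and such that the following holds. For each $e\in\mathcal E$ and a suitable choice of $u$, there is a regular function $\chi_e$ on $W$ satisfying:
\begin{enumerate}
\item[(1)] $\chi_e\circ\pi_e$ vanishes to order at least $2k$ along $b(P)$,
\item[(2)] for every $K$-small perturbation $\iota$ with $K\geq M$, the functions $\rho^{-2kM}\,\chi_e\circ\pi_e\circ\iota_\nu$ are regular on $\Sigma$ and converge in $\C^\infty$ to a unit.
\end{enumerate}
\end{lemma}

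\begin{proof}
Choose a transverse vector $d$ in the plane $z=0$ with $w_e(d)\neq0$ for all $e\in\mathcal E$. For a general $x_0\in\CC$ and a small $\varepsilon>0$, let
$$R(x,z)=\Big(x_0+\frac{1+i\alpha}{1-i\alpha}(x-x_0),\,z\Big),\qquad
\alpha=\varepsilon\,(1+|x-x_0|^2+|z|^2)^{-M}.$$
Then $R^{-1}(P_j)$ lies in a hypersurface $w_d=w_d(P_j)+\kappa_j(z)$, where $\kappa_j$ is $\rho^M$ times a unit on $\Sigma_j$ and is small with $\varepsilon$. The shear
$$\sigma(p)=p+(1+w_d^2)^{-r}\prod_j\big(w_d-w_d(P_j)-\kappa_j(z)\big)\,d$$
fixes $R^{-1}(P)$ pointwise. Put $b=\sigma R\sigma^{-1}R^{-1}$. The maps $\sigma^{\pm1}-\id$ are bounded with all their derivatives, so $b$ inherits the stated decay from $R$. On $P$ we have $b=\sigma$. Hence
$$b(p)=p+\tau_j(p)\,d\qquad\text{for }p\in P_j,$$
where $\tau_j$ is $\rho^M$ times a unit on $\Sigma_j$ and is small with $\varepsilon$.

For $e\in\mathcal E$, normalize $w=w_e$ by $w(d)=1$, put $w_j=w(P_j)$, and choose $u$ with $u(d)=0$. Regard $\tau_j$ as a function of $u$. Then $\pi_e(b(P_j))$ is the graph $w=w_j+\tau_j(u)$, and
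$$\chi_e=(1+w^2)^{-rk}\prod_j\big(w-w_j-\tau_j(u)\big)^{2k}$$
satisfies (1) and (2) if $\varepsilon$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{2.6}]
For a transverse vector $e$, write $w=w_e$, and let $w'$ be a linear form vanishing on the plane $x=0$ with $w'(e)=1$. An \emph{elementary sequence} is a sequence of maps
$$p\mapsto p+\chi_e(u,w)\big(\varphi_\nu(u,w)+\psi_\nu(u,w)\,w'\big)\,e,$$
where $\varphi_\nu,\psi_\nu$ are rational $\C^{s+1}$ functions on $\R^3$ whose derivatives of order at most $s+1$ tend to zero uniformly. These maps are birational $\C^{s+1}$ diffeomorphisms, with the same $k$-jet as the identity along $b(P)$.

In Steps 1 and 2 we construct a composite $A$ of elementary sequences with the same $k$-jet as $g$ along $P$. The number of factors is bounded in terms of $k$ and $r$. Their directions, which form the set $\mathcal E$, are selected without reference to $b$. The constants are chosen in the following order: $M$ as required in Step 3, then $n>s$ as required in Step 2, and finally $K=2kM+n$.

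\medskip\noindent
\emph{Step 1. Values along $P$.}
Apply Lemma \ref{3.2} to $\iota'=g|_P$. For each $i$ we have $\iota^i-\iota^{i-1}=\theta e$, where $\theta$ is $K$-small and $\pi=\pi_e\circ\iota^i$ is good. By Lemma \ref{3.3}(2), the functions
$$\theta\big/\big(((1+|u|^2)^{-n}\chi_e)\circ\pi\big)$$
are regular on $\Sigma$ and tend to $0$ in $\C^\infty$. Since the maps $\pi$ converge to an embedding, these functions are pullbacks of smooth functions on $W$ tending to $0$ in $\C^n$. By Lemma \ref{3.1}, they are also pullbacks of rational $\C^n$ functions $\varphi$ tending to $0$ in $\C^n(W)$. The coordinate vector fields of $\R^3$ extend regularly to $W$. Hence
$$p\mapsto p+(1+|u|^2)^{-n}\chi_e\,\varphi\,e$$
is an elementary sequence, and it carries $\iota^{i-1}$ to $\iota^i$.

The composite $A'$ of these five shears agrees with $g$ on $P$. Along $P_j$, the $k$-jet of $(A')^{-1}\circ g$ therefore has the form
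\begin{equation}\label{jet}
(x,z)\mapsto(x,z)+\sum_{1\leq|\alpha|\leq k}\gamma_{j,\alpha}(z)\,(x-c_j)^\alpha,
\end{equation}
where $x-c_j$ is treated as a pair of real variables. By (b) and the decay of the five shears, the restrictions to $P_j$ of the derivatives of $A'-\id$ of order at most $k$ are $(n-k)$-null. By (ii), the same holds for $g-\id$. The chain rule shows that the coefficients $\gamma_{j,\alpha}$ are $(n-k)$-null.

\medskip\noindent
\emph{Step 2. Jets along $P$.}
Fix $j$, a transverse vector $e$, and $1\leq l\leq k$. Let $w_i,w_i'$ be the values of $w,w'$ on $P_i$, and put
$$\widetilde\chi=\chi_e\,(1+w^2)^{-rk}\prod_{i\neq j}(w-w_i)^{2k}.$$
Let $\gamma,\gamma'$ be $n'$-null sequences on $P_j$, regarded as functions of $u$. Consider the maps
\begin{equation}\label{over}
p\mapsto p+\frac{\widetilde\chi(u,w)}{\widetilde\chi(u,w_j)}\,(w-w_j)^{l-1}
\big(\gamma(u)(w-w_j)+\gamma'(u)(w'-w_j')\big)\,e .
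\end{equation}
The denominator is $\rho^{2kM}$ times a unit on $\Sigma_j$. So \eqref{over} is an elementary sequence if $n'>4kM+s$. It has the $k$-jet of the identity along the planes other than $P_j$. Along $P_j$ its jet has the form \eqref{jet}, with $(n'-4kM-k)$-null coefficients. There are no terms of degree less than $l$, and the term of degree $l$ is
\begin{equation}\label{lead}
(w-w_j)^{l-1}\big(\gamma\,(w-w_j)+\gamma'\,(w'-w_j')\big)\,e .
\end{equation}

We remove the terms of \eqref{jet} by increasing degree. For degree $1$, fix a basis $e_1,\ldots,e_4$ of transverse vectors. The linear part of \eqref{jet} at a point of $P_j$ is a matrix close to $I$ that fixes the plane $x=0$ pointwise. Changing one coordinate at a time factors it into four matrices $I+e_i\otimes\mu_i$. The forms $\mu_i$ vanish on that plane. Their coefficients are rational functions of the matrix entries, regular and zero at $I$. Each factor is thus the linear part of a map \eqref{over} with $l=1$.

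In degree $l\geq2$ the leading terms add under composition. It suffices to know that the maps $w_e^{l-1}\mu\,e$, with $e$ transverse and $\mu$ a real linear form in $x$, span the homogeneous polynomial maps $\R^2\to\R^4$ of degree $l$. By continuity, their span contains $w^{l-1}\mu\,e$ for every linear form $w$ in $x$ and every $e\in\ker w$. This gives all maps with values in the plane $x=0$. It remains to obtain the homogeneous vector fields on the $x$-plane. The fields $w^le$ are the Hamiltonian fields of the powers $w^{l+1}$, up to scalars, so they span the fields of divergence zero. The divergence of $w^{l-1}\mu\,e$ is $\mu(e)w^{l-1}$, and these span all forms of degree $l-1$. This proves the assertion. We fix a basis consisting of such maps.

In each degree, then, a bounded number of maps \eqref{over} realizes the lowest term of the remaining jet. We compose with the inverse of their product and pass to the next degree. At each stage the order of nullity of the coefficients drops by an amount bounded in terms of $k$, $r$ and $M$. Hence, for $n$ large, we obtain a composite $A''$ of elementary sequences with $k$-jet \eqref{jet}. Put $A=A'\circ A''$.

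\medskip\noindent
\emph{Step 3. Behavior at infinity.}
Define
$$h=A\circ b^{-1}\circ A^{-1}\circ b .$$
Since $A$ has the $k$-jet of the identity along $b(P)$, the map $h$ has the same $k$-jet along $P$ as $A$, and hence as $g$.

The form of elementary sequences shows that $A^{\pm1}$ tend to the identity in $\C^{s+1}$ on compact sets, and that
$$|A^{\pm1}(p)-p|\leq\varepsilon_\nu(1+|p|),\qquad\varepsilon_\nu\to0.$$
Their derivatives of order at most $s+1$ are $O((1+|p|)^c)$, uniformly in $\nu$, where $c$ depends only on $s$ and the number of factors. Now
$$A\circ b^{-1}\circ A^{-1}-\id=(A\circ b^{-1}-A)\circ A^{-1}.$$
The mean value theorem, the chain rule and the decay of $b^{\pm1}-\id$ give
$$|\partial^\alpha(h-\id)(p)|\leq C\,(1+|p|)^{c'-2M}\qquad\text{for }|\alpha|\leq s .$$
Here $C$ is independent of $\nu$, and $c'$ depends only on $s$, $k$ and $r$. Choose $M$ with $2M>c'+s$. Since $h$ tends to the identity in $\C^s$ on compact sets, it follows that $h-\id$ is $s$-null. This proves Theorem \ref{2.6}.
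\end{proof}

\end{document}
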